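\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\cz}{{\mathbb C}}
\newcommand{\gz}{{\mathbb Z}}
\newcommand{\rz}{{\mathbb R}}
\newcommand{\bz}{{\mathbb B}}
\newcommand{\tz}{{\mathbb T}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\frakA}{\mathfrak{A}}
\newcommand{\frakB}{\mathfrak{B}}
\newcommand{\frakQ}{\mathfrak{Q}}
\newcommand{\frakp}{\mathfrak{p}}
\newcommand{\scrC}{\mathscr{C}}
\newcommand{\scrS}{\mathscr{S}}
\newcommand{\Hom}{\mathrm{Hom}}
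\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\lra}{\longrightarrow}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[A Newlander-Nirenberg theorem for complexes]%
{A Newlander-Nirenberg theorem for\\ complexes of differential operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a formally exact complex of differential operators with smooth coefficients has holomorphic coefficients in suitable complex coordinates and frames, provided that its characteristic variety meets each non-trivial real translate of itself in codimension at least two and that its symbol module satisfies a normality condition. These assumptions involve only the principal symbols at one point. They allow operators of any order, singular characteristic varieties and real characteristics; for the Dolbeault complex one recovers the theorem of Newlander and Nirenberg. For this class of complexes we deduce a smooth Cartan-K\"ahler theorem and, in the elliptic case, the Poincar\'e lemma conjectured by Spencer. If the condition also holds for complex translates, the holomorphic complex is determined by finitely many Taylor coefficients. We also prove that the same geometric condition prevents elliptic boundary conditions, where any are needed, from being differential, even if the Atiyah-Bott obstruction vanishes.
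\end{abstract}

\maketitle

{\small
\tableofcontents
}

\section{Introduction}\label{sec:intro}

This paper deals with the local structure of complexes of differential operators with smooth coefficients. We ask how strongly the identities $A_{j+1}A_j=0$ restrict the coefficients, and find that the answer is governed by the complex characteristic variety $V$ at a single point. Call a covector $\xi\not=0$ an \emph{axis} if $V\cap(V+\xi)$ has codimension at most one in $V$. We shall show that if $V$ has no real axis and the symbol module satisfies a normality condition, then all coefficients become holomorphic functions of suitable complex-valued coordinates after a change of frames (Theorem \ref{thm:main}). A complex with real coefficients becomes real analytic after an ordinary change of coordinates and frames. No ellipticity is required. Such a complex therefore has as many local solutions as the formal theory predicts and, if it is elliptic, it satisfies the Poincar\'e lemma and has the strong unique continuation property (Theorem \ref{thm:solv}). If there is no complex axis either, finitely many Taylor coefficients determine the holomorphic complex (Theorem \ref{thm:finite}).

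Our basic tool is the linearization of the equations $A_{j+1}A_j=0$, viewed as a non-linear system for the coefficients. In Section \ref{sec:04} we compute its symbol by commutative algebra and find that, modulo changes of coordinates and frames, it is elliptic at every covector which is not an axis. The strategy of then fixing a gauge and using analyticity for elliptic systems is that of Malgrange's proof \cite{Mal69} of the Newlander-Nirenberg theorem; see also DeTurck and Kazdan \cite{DK}, Hill and Taylor \cite{HT}, and Street \cite{Str}. In our situation the gauge group has infinite-dimensional stabilizers, and it contains complex changes of coordinates, which lead to the hypo-analytic structures of Baouendi, Chang and Treves \cite{BCT}. Section \ref{sec:05} deals with both points.

Our starting point was the work of Schulze and Seiler \cite{SS}. They complement every elliptic complex on a compact manifold with boundary to a Fredholm problem, and show that global projections can be avoided exactly when the Atiyah-Bott obstruction vanishes. Their construction rests on the flexibility of pseudodifferential complexes: any exact sequence of principal symbols comes from a complex \cite[Section 5.2]{SS}. Kupferman and Leder \cite{KL} have recently used a related lifting. The present results show that complexes of \emph{differential} operators behave in the opposite way. This also affects boundary conditions. In Section \ref{sec:07} we prove that, if the conormal is not an axis, then either the boundary symbol is already exact or no differential boundary value problem is elliptic. So the pseudodifferential operators in \cite{SS} cannot be avoided, even when the projections can.

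Boundary value problems for complexes were originally a means of proving local solvability. Spencer conjectured that the compatibility complex of a formally integrable elliptic system with smooth coefficients is locally exact, and proposed a Neumann problem on small balls for the proof; see \cite{Spe}, \cite{Tar} and \cite{ST}. The conjecture is known for analytic coefficients, cf.\ \cite{Gol}, \cite{Spe}, \cite{AN}. For smooth coefficients the classical results assume either the $\delta$-estimate, as in Sweeney \cite{Swe} and MacKichan \cite{Mac}, or simple characteristics, as in Guillemin \cite{Gui}. The conclusion that the system itself is analytic in suitable coordinates is familiar for special first order structures, from the theorems of Newlander and Nirenberg \cite{NN}, Nirenberg \cite{Nir57}, and Koszul and Malgrange \cite{KM}. We know of no published result of this kind for general overdetermined systems. Our theorem gives Spencer's conjecture for the complexes satisfying its hypotheses; it makes no assertion about the others.

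The three classical theorems just mentioned are special cases, as explained in Section \ref{sec:03.2}. In Section \ref{sec:03.3} we verify the hypotheses for almost every symbol of a system of $c\ge2$ scalar equations of the same order $m\ge2$ in at least $c+4$ variables. Section \ref{sec:03.4} shows that neither real axes nor arbitrary multiple characteristics can be allowed.

\section{Complexes and their symbol modules}\label{sec:02}

In this section we fix the notation and introduce the hypotheses. Until Section \ref{sec:07} we work near the origin of $\rz^n$.

\subsection{Formally exact complexes}\label{sec:02.1}

A \emph{weighted space} is a finite-dimensional complex vector space $E=\bigoplus_{k\in\gz}E^{(k)}$. We write $W$ for the operator which equals $k$ on $E^{(k)}$. In a polynomial $a(\zeta)$, $\zeta\in\cz^n$, with values in $\Hom(E,E')$, a term $\zeta^\alpha c$ with $c:E^{(k)}\to E'^{(k')}$ is given the \emph{weight} $k'-k-|\alpha|$. We call $a$ \emph{homogeneous of order $m$} if all its terms have weight $-m$, and \emph{admissible} if all its terms have weight $\ge0$. The admissible polynomials form a weighted space $\calA(E,E')$.

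An \emph{admissible operator} is a differential operator $a(x,\partial)$, where $a$ is a smooth function with values in $\calA(E,E')$ and the coefficients stand to the left of the derivatives. Its \emph{principal symbol} is the part of $a$ of weight $0$. We shall study complexes
\begin{equation}\label{eq:complex}
 \frakA:\ \scrC^\infty(U,E_0)\xrightarrow{A_0}\scrC^\infty(U,E_1)\xrightarrow{A_1}\ldots
 \xrightarrow{A_{\ell-1}}\scrC^\infty(U,E_\ell),\qquad \ell\ge2,
\end{equation}
of admissible operators $A_j=a_j(x,\partial)$ in a neighbourhood $U$ of $0$. The $E_j$ may be zero, and we may assume that their weights are non-negative. A complex of operators of orders $\mu_j$ is included by giving $E_j$ the weight $\mu_0+\ldots+\mu_{j-1}$. We denote by $\sigma_j(\zeta)$ the principal symbol of $A_j$ at $x=0$, and write $a=(a_j)$, $\sigma=(\sigma_j)$.

By \emph{rescaling} we mean conjugation with $u(x)\mapsto\eps^Wu(\eps x)$. It replaces a coefficient $c(x)$ of weight $k$ by $\eps^kc(\eps x)$. Hence, as $\eps\to0$, the rescaled $a$ tends to $\sigma$ with all derivatives, uniformly on bounded sets.

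Let $S=\cz[\zeta]$ and let $F_j=S\otimes E_j^*$ be the free module of row vectors, graded by giving the dual of $E_j^{(k)}$ the degree $k$. Right multiplication with the $\sigma_j$ yields a complex of graded modules
\begin{equation}\label{eq:F}
 F:\ F_\ell\lra\ldots\lra F_1\lra F_0.
\end{equation}

\begin{definition}
$\frakA$ is called \emph{formally exact at $0$} if \eqref{eq:F} is exact at $F_1,\ldots,F_{\ell-1}$. Its \emph{symbol module} is $M=F_0/F_1\sigma_0$, and its \emph{characteristic variety} is the cone $V=\mathrm{supp}\,M\subset\cz^n$. A formally exact complex is called \emph{elliptic at $0$} if $V\cap\rz^n\subset\{0\}$.
\end{definition}

These complexes arise as compatibility complexes of formally integrable systems $A_0u=f$, by lifting a graded free resolution of $M$; see \cite{Spe} and \cite{Tar} for the formal theory. Since \eqref{eq:F} can be continued to a free resolution, and this resolution splits locally outside $V$, we have
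\begin{equation}\label{eq:pointwise}
 \mathrm{ker}\,\sigma_j(\zeta)=\mathrm{im}\,\sigma_{j-1}(\zeta),\qquad \zeta\notin V,\quad 0\le j\le\ell-1,
\end{equation}
where $\sigma_{-1}=0$. Thus ellipticity has its usual meaning.

\subsection{Axes of the characteristic variety}\label{sec:02.2}

\begin{definition}
Let $V\subset\cz^n$ be an algebraic cone of pure dimension $d$. A vector $\xi\in\cz^n\setminus\{0\}$ is an \emph{axis} of $V$ if $V\cap(V+\xi)$ is non-empty and has dimension at least $d-1$.
\end{definition}

Non-zero complex multiples of an axis are axes. If $V$ is irreducible and $\xi\notin V$, then $\xi$ is an axis precisely when the projection along $\xi$ is not generically injective on $V$. Such exceptional centres of projection were studied by B.~Segre, see \cite{CC}.

We shall use the following conditions on the symbol module:
\begin{itemize}
\item[(M1)] $V$ has pure dimension $d$, and $M$ satisfies Serre's condition $(S_2)$, i.e., $\mathrm{depth}\,M_\frakp\ge\min(2,\dim M_\frakp)$ for all primes $\frakp$ in the support of $M$.
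\item[(M2)] The annihilator of $M$ is a radical ideal.
\item[(M3)] Every endomorphism of $M$ of degree one is multiplication by a linear form.
\end{itemize}
For a system with one unknown function we have $M=S/I$, and (M3) is automatic. Then (M1) and (M2) hold if $S/I$ is normal, or if it is reduced and Cohen-Macaulay. More generally, all three conditions hold for reflexive modules of rank one over a normal quotient of $S$.

\section{Holomorphic models of smooth complexes}\label{sec:03}

\subsection{The main results}\label{sec:03.1}

By \emph{complex coordinates} we mean smooth complex-valued functions $Z=(Z_1,\ldots,Z_n)$ whose differentials are linearly independent over $\cz$. They determine commuting complex vector fields $L=(L_1,\ldots,L_n)$ by
 $$df=\sum_k L_kf\,dZ_k.$$
If $h$ is holomorphic, then $L^\alpha(h\circ Z)=(\partial^\alpha h)\circ Z$. In particular, the germ $h\circ Z$ determines the germ $h$.

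\begin{definition}\label{def:model}
A complex $\frakB$ of admissible operators $b_j(z,\partial_z)$, with coefficients holomorphic near $0\in\cz^n$, is a \emph{holomorphic model} of $\frakA$ if near $0\in\rz^n$
\begin{equation}\label{eq:model}
 G_{j+1}^{-1}A_jG_j=b_j(Z,L),\qquad j=0,\ldots,\ell-1.
\end{equation}
Here $Z=x+O(|x|^2)$ are complex coordinates, and the $G_j$ are admissible operators with admissible inverses whose principal symbols at $0$ are the identity.
\end{definition}

If each $E_j$ has a single weight, the $G_j$ are just invertible matrix functions. The normalizations ensure that $\frakB$ has the principal symbols $\sigma_j$ at $0$. We can now state the main theorem.

\begin{theorem}\label{thm:main}
Let $\frakA$ be formally exact at $0$. Assume that \emph{(M1)} and \emph{(M2)} hold and that $V$ has no real axis.
\begin{itemize}
\item[a$)$] If \emph{(M3)} holds, then $\frakA$ has a holomorphic model.
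\item[b$)$] If the principal symbols of $\frakA$ do not depend on $x$, then $\frakA$ has a holomorphic model with $Z=x$, whether or not \emph{(M3)} holds.
\end{itemize}
In both cases, if $\frakA$ has real coefficients, then $Z$ and the $G_j$ can be chosen real.
\end{theorem}

For a power series with values in a weighted space $E$, we define the \emph{degree} of a term $x^\alpha e$ with $e\in E^{(k)}$ to be $|\alpha|+k$.

\begin{theorem}\label{thm:solv}
Let $\frakA$ be as in part a$)$ or b$)$ of Theorem $\mathrm{\ref{thm:main}}$.
\begin{itemize}
\item[a$)$] Let $u_0$ be a polynomial, homogeneous with respect to the degree, such that $\sigma_0(\partial)u_0=0$. Then $A_0u=0$ has a smooth solution near $0$ whose Taylor series is $u_0$ plus terms of higher degree.
\item[b$)$] If $\frakA$ is elliptic at $0$, then it is exact on germs at $0$ of smooth functions in the positions $1,\ldots,\ell-1$.
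\item[c$)$] If $\frakA$ is elliptic at $0$, then every smooth solution of $A_0u=0$ has the form $G_0(h\circ Z)$ near $0$, with $h$ holomorphic. In particular, $u$ vanishes near $0$ if its Taylor series does.
\end{itemize}
\end{theorem}

By induction on the degree, a) shows that every formal power series solution agrees to any prescribed order with a smooth solution. This is the conclusion of the Cartan-K\"ahler theorem.

\begin{theorem}\label{thm:finite}
Let $\frakA$ be formally exact at $0$. Assume that \emph{(M1)--(M3)} hold and that $V$ has no axis in $\cz^n$. Then there is an integer $k$, depending only on $\sigma$, with the following property. If the coefficients of a complex $\frakA'$ of the form \eqref{eq:complex} agree with those of $\frakA$ to order $k$ at $0$, then $\frakA$ and $\frakA'$ have a common holomorphic model.
\end{theorem}

Theorem \ref{thm:main} will be proved in Sections \ref{sec:04} and \ref{sec:05}, the other two in Section \ref{sec:06}. Let us first look at some examples.

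\subsection{Example: The Dolbeault complex}\label{sec:03.2}

Let $P_1,\ldots,P_c$ be scalar operators of order $m$ which are in involution, in the sense that
\begin{equation}\label{eq:invol}
 [P_i,P_j]=\sum_kQ_{ij}^kP_k,\qquad \mathrm{ord}\,Q_{ij}^k\le m-1.
\end{equation}
Then $A_0u=(P_ju)_j$ and $A_1f=(P_if_j-P_jf_i-\sum_kQ^k_{ij}f_k)_{i<j}$ form a complex. If the principal symbols $p_1,\ldots,p_c$ at $0$ are a regular sequence, then \eqref{eq:F} is the beginning of the Koszul resolution of $M=S/(p_1,\ldots,p_c)$. So the complex is formally exact, and (M1) and (M3) hold.

Take $m=1$ and linearly independent vector fields $P_j$. Then (M2) holds, $V$ is a linear space, and its axes are its own non-zero elements. Absence of real axes is thus the same as ellipticity. Applied to linear functions $u_0$, Theorem \ref{thm:solv}.a) gives $n-c$ solutions with independent differentials. This is Nirenberg's theorem on elliptic structures and, for $n=2c$, the Newlander-Nirenberg theorem. Similarly, Theorem \ref{thm:main}.b) applies to the complex of an integrable operator $\overline\partial+\alpha$ on a vector bundle, and constant $u_0$ give the Koszul-Malgrange theorem.

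\subsection{Example: Systems of higher order}\label{sec:03.3}

Consider \eqref{eq:invol} with $m\ge2$ and $2\le c\le n-4$. Assume that the $p_j$ define a smooth projective complete intersection, as is generically the case. Then (M1)--(M3) hold, and the ring $M$ is factorial by the Grothendieck-Lefschetz theorem \cite[Expos\'es XI, XII]{Gro}.

\begin{lemma}
If $\xi$ is an axis, the derivatives $\partial_\xi p_1,\ldots,\partial_\xi p_c$ have a non-constant common factor. For almost all complex $(p_1,\ldots,p_c)$ there is no real axis. If $(c,m)\not=(2,2)$, there is no axis at all for $(p_1,\ldots,p_c)$ outside a proper algebraic subset.
\end{lemma}
\begin{proof}
The polynomials $p_j(\zeta)$ and $p_j(\zeta+\xi)-p_j(\zeta)$ vanish on $V\cap(V-\xi)$. Hence $p_j$ and $\partial_\xi p_j$ vanish on the asymptotic cone of this set, which has dimension at least $d-1$. Since $M$ is factorial, the $\partial_\xi p_j$ have a non-constant homogeneous common factor in $M$. The same is true in $S$, because $M$ and $S$ agree in degrees below $m$.

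For fixed $\xi\not=0$, the linear map $\partial_\xi$ is onto the forms of degree $m-1$. Among $c$-tuples of such forms, those with a common factor have complex codimension at least $(c-1)\binom{n+m-3}{m-1}$, as one sees by fixing a non-zero member and one of its finitely many irreducible factors. This number is at least $n-1$, with equality only for $(c,m)=(2,2)$. It remains to note that the direction of $\xi$ depends on $n-1$ real, respectively complex, parameters.
\end{proof}

For an explicit non-elliptic example, let $M$ be the coordinate ring of the normal variety $V$ of $(r\times s)$-matrices of rank at most one, $r,s\ge3$. This is the symbol module of John's ultrahyperbolic system. Here $d=r+s-1$. The set $V\cap(V+\xi)$ has dimension $\max(r,s)$ if $\xi$ has rank one, has dimension $2$ if $\xi$ has rank two, and is empty for larger rank. So there is no axis.

Moreover, a product of two cones without real axes has no real axis. Products of the above examples therefore satisfy our hypotheses, and their projective characteristic varieties are singular.

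\subsection{Example: Two operators in the plane}\label{sec:03.4}

Let $w=x_1+ix_2$, and let $f$ be smooth and flat at $0$, without vanishing in a neighbourhood of $0$. We regard a single operator as a complex with $E_2=0$.

For $\partial_w\partial_{\bar w}+f$, conditions (M1)--(M3) hold, and $V\cap(V+\xi)$ has codimension exactly one for all real $\xi\not=0$. A second order operator in two variables with distinct characteristics is a product of two first order operators plus a function. This function, the Laplace invariant, is unique once the characteristics are ordered. If there were a holomorphic model, $f$ would thus be a non-vanishing function times a holomorphic function of $Z$, which is impossible.

For $\partial_{\bar w}^2+f\partial_w$ there is no real axis, and only (M2) fails. The first order part modulo the characteristic vector field is invariant up to a non-vanishing factor, so again there is no holomorphic model.

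In the presence of real axes, Theorem \ref{thm:solv}.a) fails too, by Nirenberg's vector field with only constant solutions \cite{Nir73}.

\section{The deformation complex}\label{sec:04}

We introduce the weighted spaces
 $$\calG=\cz^n\oplus\bigoplus_{j=0}^{\ell}\calA(E_j,E_j),\quad
   \calB=\bigoplus_{j=0}^{\ell-1}\calA(E_j,E_{j+1}),\quad
   \calC=\bigoplus_{j=0}^{\ell-2}\calA(E_j,E_{j+2}),$$
where the summand $\cz^n$ has weight $-1$. For $\xi\in\cz^n$ define
\begin{equation}\label{eq:def}
 \calG\xrightarrow{\delta_0(\xi)}\calB\xrightarrow{\delta_1(\xi)}\calC
\end{equation}
by
\begin{align*}
 \big(\delta_0(\xi)(v,g)\big)_j&=\sigma_j(\zeta+\xi)\big(g_j(\zeta)+v\cdot\zeta\big)-\big(g_{j+1}(\zeta)+v\cdot\zeta\big)\sigma_j(\zeta),\\
 \big(\delta_1(\xi)\beta\big)_j&=\sigma_{j+1}(\zeta+\xi)\beta_j(\zeta)+\beta_{j+1}(\zeta)\sigma_j(\zeta).
\end{align*}
The terms of weight $-1$ in the first formula cancel. As polynomials in $\xi$, both maps are homogeneous of order $0$, and $\delta_1(\xi)\delta_0(\xi)=0$.

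For part b) of Theorem \ref{thm:main} we also need the subspace $\calB'\subset\calB$ spanned by the terms of positive weight, and the subspace $\calG'\subset\calG$ of all $(0,g)$ whose part $g^0$ of weight zero satisfies $\sigma_jg_j^0=g_{j+1}^0\sigma_j$ for every $j$. Then $\delta_0(\xi)$ maps $\calG'$ to $\calB'$.

\begin{proposition}\label{prop:exact}
Let $\frakA$ be formally exact at $0$ and satisfy \emph{(M1)} and \emph{(M2)}. If $\xi\in\cz^n\setminus\{0\}$ is not an axis, then $\calG'\to\calB'\to\calC$ is exact at $\xi$. If also \emph{(M3)} holds, then \eqref{eq:def} is exact.
\end{proposition}
\begin{proof}
We say that an element of $M\otimes E_j$ has degree $m$ if its component in $M\otimes E_j^{(k)}$ has degree $k+m$ for every $k$. Multiplication by $\sigma_j$ preserves this degree. The kernel of $\sigma_0$ in $M\otimes E_0$ is the graded module $\Hom_S(M,M)$. A polynomial $c$ with values in $\Hom(E_0,E_j)$ is an element of $F_0\otimes E_j$ and has a class $[c]\in M\otimes E_j$. Terms of weight $k$ give classes of degree $-k$, and $[1]$ corresponds to the identity of $M$.

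Let $M_\xi$ be the module presented by $\sigma_0(\zeta+\xi)$; its support is $V-\xi$. By formal exactness, the cohomology of
\begin{equation}\label{eq:ext}
 M\otimes E_0\xrightarrow{\sigma_0(\zeta+\xi)}M\otimes E_1\xrightarrow{\sigma_1(\zeta+\xi)}M\otimes E_2
\end{equation}
is $\mathrm{Ext}^1_S(M_\xi,M)$. If a prime $\frakp$ lies in the supports of both modules, then $\dim M_\frakp\ge2$, since $\xi$ is not an axis. Hence $\mathrm{depth}\,M_\frakp\ge2$ by (M1). The modules $\mathrm{Ext}^i_S(M_\xi,M)$ vanish for all $i$ below the infimum of these depths \cite[Proposition 1.2.10]{BH}. So \eqref{eq:ext} is exact.

Now let $\beta\in\calB$ with $\delta_1(\xi)\beta=0$. Then $\sigma_1(\zeta+\xi)[\beta_0]=-[\beta_1\sigma_0]=0$, and therefore
\begin{equation}\label{eq:u}
 [\beta_0]=\sigma_0(\zeta+\xi)u
\end{equation}
for some $u\in M\otimes E_0$. We have to bound the degree of $u$. Suppose $u=u_m+u_{m-1}+\ldots$ with $u_m\not=0$. The parts of degree $m$ and $m-1$ on the right of \eqref{eq:u} are
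\begin{equation}\label{eq:top}
 \sigma_0u_m\qquad\text{and}\qquad \sigma_0u_{m-1}+(\partial_\xi\sigma_0)u_m.
\end{equation}
We claim that they cannot both vanish. Assume they do, and let $p$ annihilate $M$. Then $p\cdot1=q\sigma_0$ with a polynomial matrix $q$, so that
 $$(\partial_\xi p)u_m=(\partial_\xi q)\sigma_0u_m+q(\partial_\xi\sigma_0)u_m=-q\sigma_0u_{m-1}=-pu_{m-1}=0.$$
By (M1), $M$ has no embedded primes. Hence there is an irreducible component $V_1$ of $V$ on which all these $\partial_\xi p$ vanish. By (M2), $p$ runs through the full ideal of $V$, so $\xi$ is tangent to $V_1$ at its generic points. Then $V_1+\xi=V_1$ and $\xi$ is an axis. This contradiction proves the claim.

Since $[\beta_0]$ has only components of degree $\le0$, it follows that $m\le1$. If $m=1$, then $\sigma_0u_1=0$, and (M3) gives $u_1=[v\cdot\zeta]$ for some $v\in\cz^n$. If $\beta\in\calB'$, the claim even gives $m\le0$, and we take $v=0$ without using (M3). In any case $u=[g_0+v\cdot\zeta]$ with an admissible $g_0$.

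After subtracting $\delta_0(\xi)(v,g_0,0,\ldots,0)$ from $\beta$ we have $[\beta_0]=0$. Thus $\beta_0=-g_1\sigma_0$, and $g_1$ can be chosen admissible by treating each weight separately. Subtracting the image of $g_1$ under $\delta_0(\xi)$, we achieve $\beta_0=0$. If $\beta_0=\ldots=\beta_{j-1}=0$ with $1\le j\le\ell-1$, then $\beta_j\sigma_{j-1}=0$. Exactness of \eqref{eq:F} at $F_j$ gives $\beta_j=-g_{j+1}\sigma_j$ with an admissible $g_{j+1}$, and we can remove $\beta_j$ as well. So the original $\beta$ equals $\delta_0(\xi)(v,g)$.

If $\beta\in\calB'$, then $v=0$, and the part of weight zero of this equation says that $(0,g)\in\calG'$.
\end{proof}

\section{Construction of the holomorphic model}\label{sec:05}

\subsection{The general setup}\label{sec:05.1}

The following two lemmas will be applied first to the deformation complex and later to $\frakA$ itself. Let $X_0,X_1,X_2$ be weighted spaces with weights $\ge-1$, equipped with Hermitian products for which different weights are orthogonal. Let $p_0,p_1$ be homogeneous polynomials of order $0$ such that
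 $$X_0\xrightarrow{p_0(\xi)}X_1\xrightarrow{p_1(\xi)}X_2$$
is exact for all $\xi\in i\rz^n\setminus\{0\}$. With $\omega(\xi)=-\sum\xi_k^2$ and a large integer $N$, the expressions
 $$p_j^\dagger(\xi)=\omega(\xi)^{N+W}p_j(-\bar\xi)^*\,\omega(\xi)^{-W},\qquad
   \Box=p_0p_0^\dagger+p_1^\dagger p_1$$
are homogeneous polynomials of order $2N$. On the unit sphere of $i\rz^n$ we have $p_j^\dagger=p_j^*$. There $\Box$ is invertible, and $\pi=p_0^\dagger\Box^{-1}p_0$ is the orthogonal projection onto $\mathrm{im}\,p_0^*$. Let $D=\det\Box$, a homogeneous polynomial of some degree $\mu$ without zeros in $i\rz^n\setminus\{0\}$. Then
 $$\kappa=D(1-\pi)$$
is a homogeneous polynomial of order $\mu$. It satisfies $\kappa p_0^\dagger=0$ on $i\rz^n$, hence everywhere.

We work on the torus $\tz=\rz^n/2\pi\gz^n$ with the spaces
 $$\calH^r(X)=\bigoplus_kH^{r-k}(\tz,X^{(k)}),$$
and fix an integer $s$ so large that all Sobolev exponents occurring below exceed $n/2$. Let $\Pi$ be the Fourier multiplier which equals $\pi(i\eta)$ at $\eta\in\gz^n\setminus\{0\}$ and vanishes at $\eta=0$. By homogeneity, $\Pi$ is a bounded projection in every $\calH^r(X_0)$, and
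\begin{equation}\label{eq:iso}
 p_0^\dagger(\partial)p_0(\partial):\ \Pi\calH^s(X_0)\lra\Pi\calH^{s-2N}(X_0)
\end{equation}
is an isomorphism.

For small $v\in H^{s+1}(\tz,\cz^n)$ let $Z=x+v$. The associated vector fields $L_k$ are defined on $\tz$ and have coefficients in $H^s$. As operators $H^r\to H^{r-1}$, $n/2+1<r\le s+1$, they depend holomorphically on $v$. Consequently, if $p$ is homogeneous of order $m$, then $p(L):\calH^r\to\calH^{r-m}$ is bounded and holomorphic in $v$ for the values $r\le s$ used below.

\begin{lemma}\label{lem:gauge}
Let $v$ be sufficiently small. If $f\in\calH^s(X_1)$ and $\Pi p_0^\dagger(L)f=0$, then $p_0^\dagger(L)f$ is constant.
\end{lemma}
\begin{proof}
Put $\phi=p_0^\dagger(L)f$, and let $\phi'$ be $\phi$ minus its mean value. Since the $L_k$ commute, $\kappa(L)\phi=0$. Since $\kappa(\partial)-\kappa(L)$ annihilates constants, this gives
 $$\kappa(\partial)\phi=\big(\kappa(\partial)-\kappa(L)\big)\phi'.$$
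As $\Pi\phi=0$, the left-hand side equals $D(\partial)\phi'$ up to a constant. Hence
 $$\|\phi'\|_{\calH^{s-2N}}\le C\big\|\big(\kappa(\partial)-\kappa(L)\big)\phi'\big\|_{\calH^{s-2N-\mu}}
   \le C'\|v\|_{H^{s+1}}\|\phi'\|_{\calH^{s-2N}},$$
and $\phi'=0$ for small $v$.
\end{proof}

Let $\bz\subset\tz$ be the open unit ball, and fix $\chi\in\scrC^\infty_0(\bz)$ with $\chi=1$ near $0$. Let $Y$ be the closure of $\scrC_0^\infty(\bz,X_1)$ in $\calH^s(X_1)$. The operator $\Box(\partial):\calH^s\to\calH^{s-2N}$ is Fredholm and its kernel consists of constants. It is therefore bounded below on $Y$, say by $c_0>0$.

The next lemma adapts the parameter trick from the theory of parabolic equations, cf.\ \cite{Ang}, to complex coordinates.

\begin{lemma}\label{lem:hol}
Let $v$ be small and smooth, and let $f\in\scrC^\infty(\tz,X_1)$. Let $\calN(v,f)$ be a polynomial expression in finitely many $L^\alpha f$, whose coefficients are holomorphic functions of $Z$ near $Z(\overline\bz)$. Assume that $\calN(v,f)$ is constant on $\bz$, and that
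 $$\Phi(y,\varphi)=\calN(v+\chi y,f+\varphi)-\calN(v,f),$$
extended by zero outside $\bz$, is a holomorphic map from a neighbourhood of $0$ in $\cz^n\times Y$ to $\calH^{s-2N}(X_1)$ with $\|d_\varphi\Phi(0,0)-\Box(\partial)\|<c_0$. Then $f$ is a holomorphic function of $Z$ near $0$.
\end{lemma}
\begin{proof}
The Hilbert space operator $d_\varphi\Phi(0,0)$ is bounded below, so it has a bounded left inverse $\Lambda$. By the implicit function theorem, $\Lambda\Phi(y,\varphi)=0$ has a holomorphic solution $\varphi(y)$ with $\varphi(0)=0$. Its Taylor series is the only formal solution without constant term, since the coefficients of such a solution are determined recursively.

For smooth functions $u$ define the formal power series in $y$
 $$\tau u=\sum_\alpha\frac{(\chi y)^\alpha}{\alpha!}L^\alpha u.$$
The map $\tau$ is multiplicative, and $\tau(h\circ Z)$ is the Taylor series of $h(Z+\chi y)$ if $h$ is holomorphic. Termwise differentiation gives
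 $$d(\tau u)=\sum_k\tau(L_ku)\,d(Z_k+\chi y_k).$$
In other words, the vector fields $L^y$ associated with $Z+\chi y$ satisfy $L^y_k\tau=\tau L_k$. It follows that, as formal power series,
 $$\calN(v+\chi y,\tau f)=\tau\calN(v,f)=\calN(v,f)\quad\text{on }\bz,$$
where the last step uses that $\calN(v,f)$ is constant. The coefficients of $\tau f-f$ lie in $Y$. So $\tau f-f$ is the Taylor series of $\varphi(y)$, and Cauchy's inequalities yield
 $$|L^\alpha f(x)|\le C^{|\alpha|+1}\alpha!$$
for all $\alpha$, uniformly for $x$ near $0$.

Thus $h(x,z)=\sum_\alpha L^\alpha f(x)(z-Z(x))^\alpha/\alpha!$ converges, together with its first derivatives, for $x$ near $0$ and $z$ near $Z(0)$. The series for $L_kh$ telescopes to zero, so $h$ does not depend on $x$. Setting $z=Z(x)$ gives $f=h\circ Z$.
\end{proof}

\subsection{The proof of Theorem \ref{thm:main}}\label{sec:05.2}

Consider part a). Since $V$ has no real axis, it has no imaginary one. By Proposition \ref{prop:exact} we may therefore use the previous section with $(p_0,p_1)=(\delta_0,\delta_1)$.

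Fix a real cut-off function $\psi$ which is supported in $|x|<2$ and equals $1$ near $\overline\bz$. After rescaling, we replace $a$ by $\sigma+\psi(a-\sigma)$. Then $a$ is smooth on $\tz$ and as close to $\sigma$ in $\calH^s(\calB)$ as we wish, and the operators $a_j(x,\partial)$ form a complex on $\bz$.

\subsubsection{The action of coordinates and frames}

The composition of two operators $b(x,L)$ and $b'(x,L)$ is $(b\#b')(x,L)$, where
 $$b\#b'=\sum_\alpha\frac1{\alpha!}\,\partial_\zeta^\alpha b\;L^\alpha b'.$$
Terms of weights $k$ and $k'$ contribute terms of weight $k+k'+|\alpha|$. Hence $\#$ is a bounded bilinear operation on admissible symbols of class $\calH^s$, and it is holomorphic in $v$. Moreover, by induction from
\begin{equation}\label{eq:chain}
 \partial_m=L_m+\sum_k(\partial_mv_k)L_k,
\end{equation}
we have $\partial^\alpha=\sum_{|\alpha'|\le|\alpha|}c_{\alpha\alpha'}L^{\alpha'}$, with $c_{\alpha\alpha'}\in H^{s-|\alpha|+|\alpha'|}$ depending holomorphically on $v$.

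For small $\gamma=(v,g)\in\calH^s(\calG)$ put $G_j=1+g_j(x,L)$. The Neumann series with respect to $\#$ provides an admissible inverse. We define $b=\Theta(a,\gamma)$ by
 $$b_j(x,L)=G_{j+1}^{-1}\,a_j(x,\partial)\,G_j.$$
Then $\Theta$ is holomorphic near $(\sigma,0)$, with values in $\calH^s(\calB)$, and $\Theta(a,0)=a$. By \eqref{eq:chain}, rewriting $\partial_m$ in terms of $L$ changes its symbol, to first order in $v$, by that of $[\partial_m,v\cdot\partial]$. By the Leibniz rule the same holds for $\sigma_j(\partial)$. So $d_\gamma\Theta(\sigma,0)(v,g)$ consists of the symbols of the operators
 $$\sigma_j(\partial)\big(g_j(x,\partial)+v\cdot\partial\big)-\big(g_{j+1}(x,\partial)+v\cdot\partial\big)\sigma_j(\partial).$$
This means that
\begin{equation}\label{eq:lin}
 d_\gamma\Theta(\sigma,0)=\delta_0(\partial).
\end{equation}
Finally, write $b=\sigma+\beta$ and $\beta\#\beta=(\beta_{j+1}\#\beta_j)_j$. The $b_j(x,L)$ form a complex precisely where
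\begin{equation}\label{eq:MC}
 \delta_1(L)\beta+\beta\#\beta=0.
\end{equation}
In our situation this holds on $\bz$, for every choice of $\gamma$.

\subsubsection{The choice of the gauge}

Consider the equation
 $$\Pi\,\delta_0^\dagger(L)\big(\Theta(a,\gamma)-\sigma\big)=0,\qquad \gamma\in\Pi\calH^s(\calG).$$
It is satisfied at $(\sigma,0)$. By \eqref{eq:lin}, its derivative with respect to $\gamma$ at this point is the isomorphism \eqref{eq:iso}. So for $a$ near $\sigma$ there is a unique small solution $\gamma(a)$, and it depends holomorphically on $a$.

By uniqueness, $a\mapsto\gamma(a)$ commutes with the translations of $\tz$. As $a$ is smooth, the map $t\mapsto a(\cdot+t)$ is smooth with values in $\calH^s$. Hence so is $t\mapsto\gamma(\cdot+t)$, which shows that $\gamma$ is smooth. The same argument applies to $\beta$ and to the coefficients of the $G_j^{-1}$.

By Lemma \ref{lem:gauge}, $\delta_0^\dagger(L)\beta$ is constant. Together with \eqref{eq:MC} this shows that
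 $$\calN(v,\beta):=\Box(L)\beta+\delta_1^\dagger(L)(\beta\#\beta)$$
is constant on $\bz$. This expression is a polynomial with constant coefficients in the $L^\alpha\beta$. It is holomorphic near $0$ as a map $H^{s+1}\times\calH^s\to\calH^{s-2N}$, and $d_\beta\calN(0,0)=\Box(\partial)$. Since $(v,\beta)\to0$ as $a\to\sigma$, Lemma \ref{lem:hol} applies. Thus $b$ is a holomorphic function of $Z$ near $0$, and \eqref{eq:model} follows after undoing the rescaling.

It remains to meet the normalizations of Definition \ref{def:model}. We first replace $Z$ by $Z'(0)^{-1}(Z-Z(0))$. Then we replace $G_j$ by $G_j\Gamma_j(L)^{-1}$, where $\Gamma_j$ is the principal symbol of $G_j$ at $0$. Both steps preserve the holomorphy of the coefficients. This proves a).

For b) we use $\calG'$ and $\calB'$ in place of $\calG$ and $\calB$. By assumption, $a-\sigma$ takes values in $\calB'$. If $\gamma$ takes values in $\calG'$, then $v=0$ and the principal symbols of the $G_j$ intertwine the $\sigma_j$. Hence $\Theta(a,\gamma)-\sigma$ takes values in $\calB'$, and the proof applies without further change.

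If $a$ is real, we choose the Hermitian products real. All maps used to define $\gamma(a)$ then commute with complex conjugation, so $\gamma(a)$ is real by uniqueness. The proof of Theorem \ref{thm:main} is complete. \qed

\section{Complexes in spaces of power series}\label{sec:06}

\subsection{Bounded homotopies}\label{sec:06.1}

The material of this subsection is a version of the method of privileged neighbourhoods, cf.\ the appendix of \cite{Mal72}. We include proofs, since we need it with weights.

Fix $\rho\in(0,\infty)^n$. For a formal power series $u=\sum_ku^{(k)}$ with values in a weighted space $E$, put
 $$|u|_m=\max\big\{\rho^{-\alpha}|\partial^\alpha u^{(k)}(0)|\;\big|\;|\alpha|+k=m\big\},\qquad
   \|u\|=\sum_{m\ge0}\frac{|u|_m}{m!}.$$
For $r\ge0$ let $\calP_r(E)$ be the Banach space of all series with $\|u\|<\infty$ which contain only terms of degree $\ge r$. These series converge near $0$. Conversely, rescaling multiplies the terms of degree $m$ by $\eps^m$, so every convergent series has finite norm after rescaling.

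For scalar series, $\partial_j$ is bounded from weight $k$ to weight $k+1$, and raising the weight does not increase the norm. If $u,u'$ have weights $k,k'\ge0$ and $uu'$ is given the weight $k+k'$, then
\begin{equation}\label{eq:prod}
 \|uu'\|\le\|u\|\,\|u'\|.
\end{equation}
This follows from the Leibniz rule and $\binom{|\alpha|}{i}\le\binom{|\alpha|+k+k'}{i+k}$. In particular, an admissible operator $b(z,\partial_z)$ between spaces with non-negative weights maps $\calP_r$ to $\calP_r$, with norm at most $C\|b\|$.

\begin{lemma}\label{lem:split}
Given finitely many homogeneous polynomials $p$ of order $0$, one can choose $\rho$ such that for each of them there is a degree preserving linear map $h$ with
 $$p(\partial)hp(\partial)=p(\partial),\qquad hp(\partial)h=h,\qquad |hu|_m\le C|u|_m\quad\text{for all }m.$$
\end{lemma}
\begin{proof}
Let $p$ take values in $\Hom(E,E')$. Under the pairing $(f(\partial)u)(0)$, the operator $p(\partial)$ is the transpose of the map $P:S\otimes E'^*\to S\otimes E^*$, $f\mapsto fp$. Up to constants independent of $m$, the norm $|\cdot|_m$ is dual to the norm $\sum\rho^\alpha|f_\alpha|$ on elements of degree $m$.

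Choose a homogeneous basis of $E^*$. Order the monomials of $S\otimes E^*$ first by the basis vector and then lexicographically. Let $Pf_1,\ldots,Pf_t$ be a homogeneous Gr\"obner basis of $\mathrm{im}\,P$ with leading coefficients $1$. Choose $\rho_1\gg\ldots\gg\rho_n$, and afterwards positive factors for the norms of the basis vectors, such that the leading term of each $Pf_i$ has at least twice the norm of the rest. One choice of $\rho$ serves for all given $p$.

We define linear maps $Q$, $T$, $R$ on monomials $e$. If $e$ is divisible by a leading term, fix $i$ and $\alpha$ such that $e$ is the leading term of $\zeta^\alpha Pf_i$, and put
 $$Qe=\zeta^\alpha f_i,\qquad Te=e-PQe,\qquad Re=0.$$
Otherwise put $Qe=0$, $Te=0$ and $Re=e$. These maps preserve degrees, $Q$ is bounded, $\|T\|\le1/2$, and $1-T=PQ+R$. So $H=Q(1-T)^{-1}$ is bounded, and $1-PH$ maps into $\mathrm{im}\,R$. The Gr\"obner property gives $\mathrm{im}\,P\cap\mathrm{im}\,R=0$, and hence $PHP=P$. Now take for $h$ the transpose of $HPH$.
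\end{proof}

Let $h_0,h_1$ belong to $p_0,p_1$. In every degree in which $\mathrm{ker}\,p_1(\partial)=\mathrm{im}\,p_0(\partial)$, the map $1-h_1p_1(\partial)$ takes values in $\mathrm{im}\,p_0(\partial)$. There we obtain
\begin{equation}\label{eq:homotopy}
 1=p_0(\partial)h'+h_1p_1(\partial),\qquad h'=h_0\big(1-h_1p_1(\partial)\big).
\end{equation}

\begin{proposition}\label{prop:holP}
Let $\frakB$ be a complex of admissible operators $B_j$ with holomorphic coefficients which is formally exact at $0$. After rescaling with any sufficiently small $\eps$, it is exact on the spaces $\calP_r$, $r\ge0$, in the positions $1,\ldots,\ell-1$. In particular, it is exact there on germs of holomorphic functions.
\end{proposition}
\begin{proof}
In each degree, the complex of the $\sigma_j(\partial)$ is dual to \eqref{eq:F}. So \eqref{eq:homotopy} holds for $(p_0,p_1)=(\sigma_{j-1},\sigma_j)$. The rescaled $B_j$ tend to $\sigma_j(\partial)$ in operator norm. Hence $K=B_{j-1}h'+h_1B_j$ satisfies $\|K-1\|<1$ for small $\eps$. Now $K$ maps the closed subspace $\mathrm{ker}\,B_j$ into $\mathrm{im}\,B_{j-1}\subset\mathrm{ker}\,B_j$, and it is invertible on $\mathrm{ker}\,B_j$ by the Neumann series. So the two spaces coincide.
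\end{proof}

\subsection{The proof of Theorem \ref{thm:solv}}\label{sec:06.2}

Let $\frakB$ be a holomorphic model of $\frakA$, rescaled as in Proposition \ref{prop:holP}.

a) If $u_0$ has degree $r$, then $B_0u_0\in\calP_{r+1}$, and this element is annihilated by $B_1$. Hence $B_0u_0=B_0u_1$ with $u_1\in\calP_{r+1}$. The function $u=G_0((u_0-u_1)\circ Z)$ solves $A_0u=0$. By the normalizations in Definition \ref{def:model}, its leading term is $u_0$.

b) By \eqref{eq:model} we may assume that $A_i=b_i(Z,L)$ for all $i$. Let $A_jf=0$ near $0$, where $1\le j\le\ell-1$. In view of \eqref{eq:pointwise} we can use Section \ref{sec:05.1} with $(p_0,p_1)=(\sigma_{j-1},\sigma_j)$. We rescale, which replaces $Z$ by $\eps^{-1}Z(\eps x)$, and multiply $Z-x$, $b\circ Z-\sigma$ and $f$ by $\psi$. All data are then smooth on $\tz$ and unchanged near $\overline\bz$, and the first two are as small as we wish.

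Since \eqref{eq:iso} is invertible, the linear equation
 $$\Pi\,\sigma_{j-1}^\dagger(L)(f-A_{j-1}u)=0$$
has a unique solution $u\in\Pi\calH^s(E_{j-1})$. It depends holomorphically on the data, so it is smooth by the translation argument of Section \ref{sec:05.2}. Put $f'=f-A_{j-1}u$. Then $\sigma_{j-1}^\dagger(L)f'$ is constant by Lemma \ref{lem:gauge}, and $b_j(Z,L)f'=0$ on $\bz$. Hence
 $$\calN(v,f'):=\sigma_{j-1}(L)\sigma_{j-1}^\dagger(L)f'+\sigma_j^\dagger(L)\,b_j(Z,L)f'$$
is constant on $\bz$. It is linear in $f'$ and, as an operator on $Y$, it is close to $\Box(\partial)$. Lemma \ref{lem:hol} gives $f'=h\circ Z$ near $0$, with $h$ holomorphic and $B_jh=0$. By Proposition \ref{prop:holP}, $h=B_{j-1}\tilde h$ with a holomorphic germ $\tilde h$. Thus $f=A_{j-1}(u+\tilde h\circ Z)$ near $0$.

c) Apply the same argument with $j=0$, $\sigma_{-1}=0$ and $f'=f=G_0^{-1}u$. \qed

\subsection{The proof of Theorem \ref{thm:finite}}\label{sec:06.3}

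By Proposition \ref{prop:exact}, the sequence \eqref{eq:def} is exact for all $\xi\in\cz^n\setminus\{0\}$. The corresponding complex of graded free $\cz[\xi]$-modules therefore has middle homology supported at the origin, hence of finite dimension. By duality there is a $k\ge0$ such that \eqref{eq:homotopy} holds for $(p_0,p_1)=(\delta_0,\delta_1)$ in all degrees $>k$.

Let $\frakA'$ agree with $\frakA$ to order $k$. By Theorem \ref{thm:main} the two complexes have holomorphic models $\frakB$ and $\frakB'$, with symbols $b$ and $b'$. Normalized formal changes of coordinates and frames preserve congruence modulo terms of degree $>k$. So the Taylor series of the transformations in \eqref{eq:model} combine to a formal transformation which carries $b'$ to $b$ modulo such terms. We truncate it at a high order and apply it to $\frakB'$. This gives another holomorphic model of $\frakA'$, so we may assume that $b'-b$ has only terms of degree $>k$. After rescaling, $b$ and $b'$ are holomorphic and uniformly close to $\sigma$ on a large fixed polydisc.

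By \eqref{eq:prod}, the formulas of Section \ref{sec:05.2} define $\Theta(b',\gamma)$ as a holomorphic function of $b'\in\calP_0(\calB)$ and of small $\gamma=(v,g)\in\calP_{k+1}(\calG)$. With $Z=z+v$, the composition $b\circ Z$ is also holomorphic in $(b,v)$, by substitution into a power series in the Banach algebra $\calP_0(\cz)$. The difference
 $$e=\Theta(b',\gamma)-b\circ Z$$
lies in $\calP_{k+1}(\calB)$. At $b=b'=\sigma$, $\gamma=0$ it vanishes and has the derivative $\delta_0(\partial)$ with respect to $\gamma$. Since $h_0\delta_0(\partial)$ is a bounded projection onto $\mathrm{im}\,h_0$, the implicit function theorem gives a small $\gamma\in\mathrm{im}\,h_0$ with $h_0e=0$.

Both $\Theta(b',\gamma)-\sigma$ and $b\circ Z-\sigma$ are small solutions of \eqref{eq:MC}, with the same vector fields $L$. Subtracting the two equations yields $\|\delta_1(\partial)e\|\le\theta\|e\|$, where $\theta\to0$ as $\eps\to0$. On the other hand, \eqref{eq:homotopy} and $h_0e=0$ give
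 $$e=\big(1-\delta_0(\partial)h_0\big)h_1\delta_1(\partial)e.$$
Thus $\|e\|\le C\theta\|e\|$, and $e=0$ for small $\eps$. So $\gamma$ is a normalized holomorphic transformation of $\frakB'$ into $\frakB$, and $\frakB$ is a model of $\frakA'$ as well. \qed

\section{Complexes on manifolds with boundary}\label{sec:07}

Let us finally return to the boundary value problems of \cite{SS}.

\subsection{Differential boundary conditions}\label{sec:07.1}

Let $0$ be a boundary point, with coordinates $(x',t)$, $t\ge0$, and write $\zeta=(\zeta',\lambda)$ and $\nu=(0,1)$. Assume that $\frakA$ is formally exact and elliptic at $0$ and that $F_\ell\to F_{\ell-1}$ is injective, so that $F$ is a free resolution of $M$. The \emph{boundary symbol} $\sigma_\partial(\frakA)$ at $\eta\in\rz^{n-1}\setminus\{0\}$ is the complex of the operators $\sigma_j(i\eta,\partial_t)$ on the spaces $\scrS(\rz_+)\otimes E_j$.

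As in \cite{SS}, a boundary value problem is a morphism $(T_j)$ from $\frakA$ to a finite complex $\frakQ$ on the boundary. It is \emph{elliptic at $0$} if the mapping cone of its boundary symbol is exact for all $\eta\not=0$; by \cite[Section 3.3]{SS} this condition is necessary for the Fredholm property in the corresponding Sobolev spaces. We call the problem \emph{differential} if $\frakQ$ consists of admissible differential operators and each $T_j$ is an admissible differential operator followed by restriction to the boundary.

\begin{theorem}\label{thm:boundary}
In this situation, let $V$ have pure dimension and assume that $\nu$ is not an axis. The following statements are equivalent:
\begin{itemize}
\item[a$)$] There is a differential boundary value problem which is elliptic at $0$.
\item[b$)$] $\sigma_\partial(\frakA)$ is exact for all $\eta\not=0$.
\item[c$)$] $V$ contains no point $(i\eta,\lambda)$ with $\eta$ real and $\re\lambda<0$.
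\end{itemize}
\end{theorem}
\begin{proof}
We use a symbolic form of the splitting of the tangential system due to Kashiwara and Kawai \cite{KK}. Since $\nu\notin V$, the module $M$ is finite over $S'=\cz[\zeta']$, and the projection $\mathrm{pr}:V\to\cz^{n-1}$ is finite. Fix a real $\eta\not=0$, and let $\calO$ be the ring of holomorphic germs at $i\eta$, with residue field $\cz$. By ellipticity, no point of $V$ over $i\eta$ has $\re\lambda=0$. Hensel's lemma therefore gives a decomposition of $\calO[\lambda]$-modules
 $$\calO\otimes_{S'}M=M_<\oplus M_>.$$
Here $M_<$ and $M_>$ are annihilated by monic polynomials $p_<$ and $p_>$ whose roots at $i\eta$ have negative and positive real part, respectively.

Let $\zeta'$ act on $\scrS=\scrS(\rz_+)$ as $i\eta$, and $\lambda$ as $\partial_t$. Since $\calO$ is flat over $S'$, the boundary symbol is
 $$\Hom_S(F,\scrS)=\RHom_{\calO[\lambda]}(M_<\oplus M_>,\scrS).$$
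The polynomial $p_>$ acts bijectively on $\scrS$, so $M_>$ does not contribute. The polynomial $p_<$ acts bijectively on the kernel of the surjective Taylor map $\scrS\to\cz[[t]]=\Hom_\calO(\calO[\lambda],\cz)$. Consequently, the Taylor map identifies the boundary symbol with the summand $\RHom_\calO(M_<,\cz)$ of $\RHom_\calO(M_<\oplus M_>,\cz)$. By Nakayama's lemma this summand vanishes only if $M_<=0$. So b) and c) are equivalent. They imply a), with $\frakQ=0$.

Now assume a). The principal symbols of $\frakQ$ define a finite complex $F'$ of finitely generated free $S'$-modules, and those of the $T_j$ define an $S'$-linear chain map $F'\to F$. The boundary symbol of the morphism is the Taylor map followed by $\Hom_{S'}(F,\cz)\to\Hom_{S'}(F',\cz)$. Ellipticity thus means that the induced map $\calO\otimes F'\to M_<$ becomes a quasi-isomorphism under $\RHom_\calO(\cdot,\cz)$. Its cone is bounded with finitely generated homology, hence acyclic by Nakayama's lemma. So
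 $$\calO\otimes H_0(F')\cong M_<\qquad\text{for every real }\eta\not=0.$$
The support $\Sigma$ of $H_0(F')$ is therefore an \emph{algebraic} set which coincides, near each point $i\eta\not=0$, with $\mathrm{pr}(V\cap\{\re\lambda<0\})$.

Suppose that $\zeta_0=(i\eta,\lambda)\in V$ with $\re\lambda<0$. Then $\eta\not=0$, as $\nu\notin V$. Let $V_1$ be an irreducible component of $V$ through $\zeta_0$. An open part of $V_1$ projects into $\Sigma$, hence all of $V_1$ does. Since $V_1$ is a cone, it contains $-\zeta_0$. A point $\zeta\in V_1$ near $-\zeta_0$ has a last coordinate with positive real part. As $\mathrm{pr}(\zeta)\in\Sigma$, there is a second point of $V$ over $\mathrm{pr}(\zeta)$, whose last coordinate has negative real part. Thus $\zeta+c\nu\in V$ for some $c\not=0$, that is, $\zeta/c\in V\cap(V-\nu)$. So the cone over $V\cap(V-\nu)$ contains an open part of $V_1$. This makes $\nu$ an axis, contrary to our assumption. Hence c) holds.
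\end{proof}

\subsection{Example: Constant coefficients}\label{sec:07.2}

Let $\frakA$ be as in Section \ref{sec:07.1} with constant coefficients, and let $V$ have pure positive dimension and no real axis. Any $\zeta\in V\setminus\{0\}$ has $\re\zeta\not=0$, and every bounded smooth domain has a boundary point at which $-\re\zeta$ is an inner conormal. Condition c) fails at this point. So $\frakA$ has no elliptic differential boundary value problem on any such domain.

This applies, for instance, to the Koszul complex of $\partial_{x_1}+i\partial_{x_2}$ and $\partial_{x_3}$ on the unit ball of $\rz^3$. Since $K^1(S^2)=0$, the Gysin sequence shows that the pull-back $K(S^2)\to K(S^*S^2)$ is surjective, so the Atiyah-Bott obstruction vanishes. By \cite{SS} this complex has elliptic boundary conditions without projections. By Theorem \ref{thm:boundary} none of them is differential.

\begin{thebibliography}{Mal72}

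\bibitem[AN81]{AN} A. Andreotti and M. Nacinovich, \emph{On analytic and $C^\infty$ Poincar\'e lemma}, Adv. in Math. Suppl. Stud. \textbf{7A} (1981), 41--93.

\bibitem[Ang90]{Ang} S. Angenent, \emph{Nonlinear analytic semiflows}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{115} (1990), 91--107.

\bibitem[BCT83]{BCT} M.S. Baouendi, C.H. Chang, and F. Treves, \emph{Microlocal hypo-analyticity and extension of CR functions}, J. Differential Geom. \textbf{18} (1983), 331--391.

\bibitem[BH93]{BH} W. Bruns and J. Herzog, \emph{Cohen-Macaulay rings}, Cambridge University Press, 1993.

\bibitem[CC01]{CC} A. Calabri and C. Ciliberto, \emph{On special projections of varieties: epitome to a theorem of Beniamino Segre}, Adv. Geom. \textbf{1} (2001), 97--106.

\bibitem[DK81]{DK} D. DeTurck and J. Kazdan, \emph{Some regularity theorems in Riemannian geometry}, Ann. Sci. \'Ecole Norm. Sup. \textbf{14} (1981), 249--260.

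\bibitem[Gol67]{Gol} H. Goldschmidt, \emph{Existence theorems for analytic linear partial differential equations}, Ann. of Math. \textbf{86} (1967), 246--270.

\bibitem[Gro68]{Gro} A. Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2)}, North-Holland, 1968.

\bibitem[Gui71]{Gui} V. Guillemin, \emph{On subelliptic estimates for complexes}, Actes du Congr\`es International des Math\'ematiciens (Nice, 1970), vol. 2, Gauthier-Villars, 1971, 227--230.

\bibitem[HT03]{HT} C.D. Hill and M. Taylor, \emph{Integrability of rough almost complex structures}, J. Geom. Anal. \textbf{13} (2003), 163--172.

\bibitem[KK72]{KK} M. Kashiwara and T. Kawai, \emph{On the boundary value problem for elliptic system of linear differential equations. I}, Proc. Japan Acad. \textbf{48} (1972), 712--715.

\bibitem[KL25]{KL} R. Kupferman and R. Leder, \emph{Elliptic pre-complexes, Hodge-like decompositions and overdetermined boundary-value problems}, Forum Math. Sigma \textbf{13} (2025), e51.

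\bibitem[KM58]{KM} J.-L. Koszul and B. Malgrange, \emph{Sur certaines structures fibr\'ees complexes}, Arch. Math. \textbf{9} (1958), 102--109.

\bibitem[Mac71]{Mac} B. MacKichan, \emph{A generalization to overdetermined systems of the notion of diagonal operators. I}, Acta Math. \textbf{126} (1971), 83--134.

\bibitem[Mal69]{Mal69} B. Malgrange, \emph{Sur l'int\'egrabilit\'e des structures presque-complexes}, Symposia Mathematica II, Academic Press, 1969, 289--296.

\bibitem[Mal72]{Mal72} B. Malgrange, \emph{\'Equations de Lie. II}, J. Differential Geom. \textbf{7} (1972), 117--141.

\bibitem[Nir57]{Nir57} L. Nirenberg, \emph{A complex Frobenius theorem}, Seminars on Analytic Functions I, Princeton, 1957, 172--189.

\bibitem[Nir73]{Nir73} L. Nirenberg, \emph{Lectures on linear partial differential equations}, CBMS Regional Conference Series 17, Amer. Math. Soc., 1973.

\bibitem[NN57]{NN} A. Newlander and L. Nirenberg, \emph{Complex analytic coordinates in almost complex manifolds}, Ann. of Math. \textbf{65} (1957), 391--404.

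\bibitem[Spe69]{Spe} D.C. Spencer, \emph{Overdetermined systems of linear partial differential equations}, Bull. Amer. Math. Soc. \textbf{75} (1969), 179--239.

\bibitem[SS19]{SS} B.-W. Schulze and J. Seiler, \emph{Elliptic complexes on manifolds with boundary}, J. Geom. Anal. \textbf{29} (2019), 656--706. Section numbers refer to the arXiv version.

\bibitem[ST07]{ST} A. Shlapunov and N. Tarkhanov, \emph{Formal Poincar\'e lemma}, Preprint 2007/02, Institut f\"ur Mathematik, Universit\"at Potsdam, 2007.

\bibitem[Str18]{Str} B. Street, \emph{Sharp regularity for the integrability of elliptic structures}, arXiv:1810.10057.

\bibitem[Swe68]{Swe} W.J. Sweeney, \emph{The $D$-Neumann problem}, Acta Math. \textbf{120} (1968), 223--277.

\bibitem[Tar95]{Tar} N. Tarkhanov, \emph{Complexes of differential operators}, Kluwer, 1995.

\end{thebibliography}

\end{document}
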